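\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}

\title[Strong Solutions of Renormalized SHE\MakeLowercase{s}]{On Strong Solutions of Renormalized Singular Stochastic Heat Equations}
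\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{60H17, 60H15, 60H50, 60J60}
\keywords{Stochastic heat equation, distributional drift, renormalization, strong solution, strong Feller property}

\begin{document}

\begin{abstract}
We construct strong solutions of the stochastic heat equation on the circle with additive space-time white noise and a drift $-\frac12V'(u)$ of any H\"older--Besov regularity $\alpha>-9/4$. Strong solutions were known down to regularity $-1$, and weak solutions down to $-3/2$. Below $-2$ the drift has to be renormalized. The reversible measure is then the loop measure of a diffusion with distributional drift, and in general it has no density w.r.t.\ the Brownian loop measure. We show that, after adding one explicit counterterm, the solutions of the regularized equations converge in probability for every sufficiently H\"older continuous initial condition. The limit is a reversible strong Feller process. The pinning drift $\delta_0'$ is covered and needs no counterterm. The proof is an induction on scales, in which reversibility controls the mean of the drift.
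\end{abstract}

\maketitle

\section{Introduction}

A random string in a potential $V$ is described by the stochastic heat equation
\begin{equation}\label{eq:she}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\dot W,\qquad b=-\tfrac12V',
\end{equation}
where $\dot W$ is space-time white noise. Formally, its reversible measure is $\exp(-\int V(v_x)\,dx)$ times a Brownian measure. Interfaces interacting with a thin layer or a wall lead to distributional drifts. The drift $\delta_0$ gives the skew equation of \cite{BZ14}, and $\delta_0'$ corresponds to pinning by the local time at zero. The dynamics of the reflected Brownian bridge \cite{GV18,AZ20} formally has a drift proportional to $\delta_0''$.

Grothaus and Renner \cite{GR26} approach the last example through simpler integration by parts formulas involving $\delta_0$. They represent the singular terms by vector measures and obtain Skorokhod decompositions of the associated Dirichlet form processes. The question behind this programme is how singular a drift can be while the equation still has a well-defined solution. In the scale $C^\alpha=B^\alpha_{\infty,\infty}(\R)$, the equation is critical at $\alpha=-3$, which is the regularity of $\delta_0''$.

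Strong well-posedness for bounded measurable drifts is due to Gy\"ongy and Pardoux \cite{GP93}. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM24} proved it for $b\in C^\alpha$ with $\alpha>-1$ and for finite measures, and they proved weak existence for $\alpha>-3/2$. Butkovsky and Mytnik \cite{BM24} added weak uniqueness in the latter range. The reversible measure of the skew equation is identified in \cite{LLZ26}. The strong Feller property was left open in \cite{BZ14}.

In this paper we obtain strong solutions for $\alpha>-9/4$. This range crosses the value $-2$, below which $b$ alone does not determine the equation (Remark \ref{rem:needed}). As in the reflected case, the Gibbs measure then need not have a density w.r.t.\ the Brownian measure. We therefore parametrize the potential by a ground state $e^h$ and write
\begin{equation}\label{eq:V}
V=\tfrac12\big(h''+(h')^2\big)+U,\qquad h\in C^\kappa(\R),\quad U\in L^\infty(\R).
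\end{equation}
The linear part of the drift has regularity $\alpha=\kappa-3$. For $\kappa<1$ the square $(h')^2$ has no meaning, and it acts as a counterterm. The Gibbs measure still makes sense. It is the $\sigma$-finite loop measure $\mu$ of the diffusion with generator $\frac12e^{-2h}\partial(e^{2h}\partial)$, weighted by $\exp(-\int U(v_x)\,dx)$. We work on the circle $\T=\R/\mathbb Z$ and write $[\,\cdot\,]_\sigma$ for the H\"older seminorm.

\begin{theorem}\label{thm:main}
For every $\kappa>3/4$ there is $\sigma<1/2$ with the following property. Let $h_n,U_n\in C_b^\infty(\R)$ satisfy $\sup_n(\|h_n\|_{C^\kappa}+\|U_n\|_\infty)<\infty$ and
\begin{equation}\label{eq:conv}
\|h_n-h\|_\infty\to0,\qquad \sup_{|y-y'|\le1}\Big|\int_y^{y'}(U_n-U)\Big|\to0 .
\end{equation}
Define $V_n$ by \eqref{eq:V}, and let $u^n$ solve \eqref{eq:she} with potential $V_n$ and initial condition $z\in C^\sigma(\T)$.
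\begin{enumerate}
\item The processes $u^n$ converge in probability, uniformly on $[0,T]\times\T$ for every $T$. The limit $u$ is adapted to the filtration of $W$ and depends only on $(h,U)$, $z$ and $W$.
\item The process $u$ is a Markov process in $C^\sigma(\T)$, reversible w.r.t.\ $\mu$. For $t>0$ and $[z]_\sigma,[z']_\sigma\le R$, its transition probabilities satisfy
\[
\|P_t(z,\cdot)-P_t(z',\cdot)\|_{\TV}\le C_{t,R}\,\|z-z'\|_\infty^{1/3}.
\]
\end{enumerate}
\end{theorem}

As usual for renormalized equations, the solution is by definition this limit. By (1), every limit in law $(v,W)$ of the pairs $(u^n,W)$ satisfies $v=u$ almost surely. So pathwise uniqueness holds among such limits.

\begin{corollary}\label{cor:main}
Let $b=-\frac12V'$ with $V\in C^{\alpha+1}$ and $\alpha>-9/4$. Let $V_n$ be mollifications of $V$, and set $b_n=-\frac12V_n'$ and $h_n=-2(1-\partial^2)^{-1}V_n$. Then the solutions of
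\[
\partial_tu^n=\tfrac12\partial_x^2u^n+\big(b_n-\tfrac12h_n'h_n''\big)(u^n)+\dot W
\]
converge in probability to a strong Feller process that does not depend on the mollifier. If $\alpha>-2$, or if $V$ is a finite signed measure, the same holds without the term $h_n'h_n''$. In particular this applies to $b=c\,\delta_0'$, $c\in\R$.
\end{corollary}

The proof rests on two short-time estimates that are uniform in the regularization. Over a time $s$, the drift contributes at most $s^{7/16+}$. If two initial conditions are locally at distance $d\ge s^{1+}$, their drift contributions differ by at most $s^{1/4+}d^{3/4}$. We prove both estimates by induction on $s$. Fluctuations are controlled by concentration in space and time. Means are controlled by detailed balance, which makes an expansion of the drift unnecessary. The same induction shows that two regularizations differ by $o(s)$ after time $s$. The comparison principle turns this into convergence.

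Several ideas come from earlier work. Splitting the drift into conditional means and martingale differences is the principle of stochastic sewing \cite{Le20,ABLM24}. Steering one solution towards another by a Girsanov shift is the generalized coupling method of \cite{KS20,BM24}. The comparison principle was used for irregular drifts in \cite{GP93}. Li, Xiong and Yang \cite{LXY26} obtain pathwise uniqueness for H\"older noise coefficients from an $L^1$ bound and a vanishing sum of approximation errors, and our last step is close to this in spirit.

\medskip
The paper is organized as follows.
\begin{itemize}
\item Section 2 fixes the setting and states the short-time estimates.
\item Section 3 contains a concentration lemma and a steering lemma.
\item Section 4 estimates the mean of the drift by reversibility.
\item Section 5 carries out the induction on scales.
\item Section 6 proves the main results. Standard facts about the Gibbs measures are collected in the appendix.
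\end{itemize}

\section{Preliminaries}

\subsection{The Considered Equations}
Fix $\kappa>3/4$ and $\Lambda<\infty$. Lowering $\kappa$ if necessary, we assume $\kappa\le 4/5$. Let $\V$ be the set of potentials \eqref{eq:V} with $h,U\in C_b^\infty(\R)$ and $\|h\|_{C^\kappa}+\|U\|_\infty\le\Lambda$. A \emph{cutoff} $J$ is either $\T$ or an arc of length at most $1/2$. Let $S_t=e^{t\partial_x^2/2}$, and let $(\F_t)$ be the underlying filtration.

A \emph{datum} $(V,J,z,f)$ consists of $V\in\V$, a cutoff, a continuous initial condition and a bounded Borel forcing. It defines a solution
\begin{gather*}
u_t=S_tz+\int_0^tS_{t-r}f_r\,dr+Z_t+D_t,\\
Z_t=\int_0^tS_{t-r}\,dW_r,\qquad D_t=-\frac12\int_0^tS_{t-r}\big(\ind_JV'(u_r)\big)\,dr .
\end{gather*}
We call $D$ the \emph{drift part}. Since $V'$ is bounded and Lipschitz, the following facts are classical, see e.g.\ \cite{Zam17}.
\begin{itemize}
\item The solution is increasing in $z$ and $f$.
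\item For $f=0$ it is reversible w.r.t.\ $\mu^V_J=\exp(-\int_JV(v_x)\,dx)\,\gamma$. Here $\gamma$ is the Brownian loop measure, under which $v(0)$ is Lebesgue distributed.
\item Adding an adapted forcing of space-time $L^2$-norm at most $\varrho$ changes the law by at most $\varrho$ in total variation (Girsanov and Pinsker).
\end{itemize}

\subsection{Exponents and Short-Time Estimates}
Set
\[
\delta=\tfrac1{12}(\kappa-\tfrac34),\quad a=\tfrac7{16}+2\delta,\quad \lambda=\tfrac14+\delta,\quad N=1+\delta,\quad \beta=\lambda+\tfrac34N=1+\tfrac74\delta .
\]
We often use that
\begin{equation}\label{eq:exp}
\tfrac{1+\kappa}4=a+\delta,\qquad a-\tfrac3{16}=\lambda+\delta,\qquad t^\lambda\theta^{3/4}\le t^{3\delta/4}\theta\quad\text{for }\theta\ge t^N .
\end{equation}
With a large absolute constant $A$, let
\[
\vartheta=\delta/A,\qquad \omega=\vartheta/A,\qquad \eta=\omega/A,\qquad \sigma=\tfrac12-\eta,\qquad Q=3/\eta .
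\]
A term $O(\cdot)$ in an exponent has an absolute constant that does not depend on $A$. The constants $C,c$ depend only on $\kappa$ and $\Lambda$. All time scales are smaller than a small constant $s_0=s_0(\kappa,\Lambda)$.

\begin{definition}
Let $\G_s=\{z:[z]_\sigma\le s^{-\eta}\}$. A datum is \emph{$s$-admissible} if $z\in\G_s$ and $\|f\|_\infty\le s^{-3/4}$. A \emph{pair} consists of two data $(V,J,z,f)$ and $(V,J',z',f')$ and a Borel set $E\subset\T$. We require that $\ind_J=\ind_{J'}$ off $E$, and that the two noises agree off $E$ and are independent on $E$. The \emph{distance} of the pair at scale $s$ is
\[
d_s(x)=s^N+\sup_{y\in\T}e^{-|x-y|/\sqrt s}\Big(|z-z'|(y)+s\sup_r|f_r-f_r'|(y)+\ind_E(y)\Big).
\]
\end{definition}

\begin{theorem}[Short-Time Estimates]\label{thm:short}
For every $V\in\V$ and $s\le s_0$, the following statement $\Hyp(s)$ holds. All $s$-admissible data and pairs with potential $V$ satisfy
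\begin{gather}
\Prob\big(\|D_s\|_\infty>s^a\ \text{ or }\ [D_s]_\sigma>s^\delta\big)\le s^Q,\tag{B}\label{B}\\
\Prob\big(\exists x:\ |D_s(x)-D_s'(x)|>s^\lambda d_s(x)^{3/4}\big)\le s^Q.\tag{H}\label{H}
\end{gather}
\end{theorem}

\subsection{Miscellaneous}\label{sec:misc}
A positive function $L$ on $\T$ is \emph{$s$-slow} if $L(y)\le e^{|x-y|/\sqrt s}L(x)$ for all $x,y$. Then $S_rL\le CL$ for $r\le s$. The functions $d_s$ and $d_s^{3/4}$ are $s$-slow.

Outside an event of probability $O(s^Q)$,
\begin{equation}\label{eq:gauss}
\sup_{r\le s}\,[Z_r]_\sigma\le\log(1/s),\qquad \sup_{r\le s}|Z_r-Z_r'|\le e^{-\operatorname{dist}(\cdot,E)/\sqrt s}+s^N .
\end{equation}
The first bound follows from Gaussian tails. For the second, note that $Z_r(x)-Z'_r(x)$ has variance at most $C\sqrt s\,e^{-2\operatorname{dist}(x,E)/\sqrt s}$, and take a union bound over a fine grid.

Suppose an interval $[0,r]$ with $r\le s$ is divided into $j$ blocks of length at most $t$, each obeying the bounds in \eqref{B}. Suppose also that $\|f\|_\infty\le s^{-3/4}$. Then \eqref{eq:gauss} gives
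\begin{equation}\label{eq:holder}
[u_r]_\sigma\le[z]_\sigma+C+\log(1/s)+jt^\delta .
\end{equation}

At a scale $t$ we use the following conventions. We put $\ell=\sqrt t\log^2(1/t)$ and $I_x=[x-\ell,x+\ell]$. Influences that reach a point through $S_r$, $r\le t$, or through the weight in $d_r$, from distance $c\ell$ are smaller than any power of $t$. A datum is \emph{tame} if
\[
[z]_\sigma\le Ct^{-\eta}/\log(1/t)\qquad\text{and}\qquad \|f\|_\infty\le\tfrac12t^{-3/4}.
\]
The constant here may grow a bounded number of times during a proof. An event is \emph{likely} if its complement has probability $O(t^{Q-1})$. We never intersect more than $O(t^{-1})$ events of probability $1-O(t^Q)$. If $\Hyp(r)$ holds for $r\le t$, then by \eqref{eq:holder} a solution with tame datum is likely to be tame at each of the restarting times used below. So \eqref{B} and \eqref{H} can be applied conditionally at these times.

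Finally, $K_t(x)$ is the expectation of $D_t(x)$ truncated at $\pm t^a$. All expectations below are of bounded or Gaussian variables. Unlikely events, including those on which a truncation is active, therefore contribute $O(t^\beta)$.

\section{Concentration and Steering}

The first lemma shows that drift parts fluctuate like a sum over independent space-time cells.

\begin{lemma}[Concentration]\label{lem:conc}
Assume $\Hyp(t)$. Let $M\le t^{-\delta/2}$, let $L$ be $s$-slow, and let $\tau_0,\dots,\tau_{M-1}\in[t,s]$. For $i<M$, let $Y_i$ be the drift part over $[it,(i+1)t]$ of one solution, or the difference of the drift parts of two solutions, started at time $it$ from $\F_{it}$-measurable data. In the second case the potentials may differ, and the noises are related as in a pair. Let $\bar Y_i$ be the corresponding function $K_t$, or difference of such functions. Suppose that on an event $G_i\in\F_{it}$ the data are $t$-admissible and $\Prob(|Y_i|\le L\text{ on }\T\mid\F_{it})\ge1-Ct^Q$. Then it is likely that, on all of $\T$,
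\[
\Big|\sum_{i<M}\ind_{G_i}S_{\tau_i}(Y_i-\bar Y_i)\Big|\le\log^3(1/t)\Big(\sum_{i<M}\sqrt{t/\tau_i}\Big)^{1/2}L+CMt^\beta .
\]
\end{lemma}

\begin{proof}
By \eqref{B} we may assume $L\le1$. Divide $\T$ into a multiple of three arcs $B$, each of length between $\ell$ and $2\ell$. Let $B^*$ be the union of $B$ and its two neighbours. Define $Y_i^B$ like $Y_i$, but with the noises outside $B^*$ replaced by a fresh independent copy during the $i$-th block, and truncate it at $\pm L$. By \eqref{H}, applied to each solution with $E=\T\setminus B^*$, it is likely that $|Y_i-Y_i^B|\le Ct^\beta$ on $B$ for all $B$ and all $i$ for which $G_i$ occurs. On $G_i$, the conditional mean of $Y_i^B$ is $\bar Y_i+O(t^Q)$.

Group the arcs by their index modulo three. Within one group, the $Y_i^B$ are independent given $\F_{it}$. Let $p_\tau$ be the heat kernel. For fixed $x$,
\[
\sum_{i,B}\Big(\int_Bp_{\tau_i}(x,y)L(y)\,dy\Big)^2\le C\ell\sum_i\tau_i^{-1/2}L(x)^2=C\log^2(1/t)\sum_i\sqrt{t/\tau_i}\,L(x)^2 .
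\]
The Azuma--Hoeffding inequality gives the claimed bound at $x$, with half the constant and with failure probability $Ce^{-c\log^4(1/t)}$. The sum is $CMt^{-1/2}$-Lipschitz in $x$, so a union bound over a grid of mesh $t^3$ finishes the proof.
\end{proof}

\begin{lemma}[Steering]\label{lem:steer}
Assume $\Hyp(r)$ for all $r\le t$. Let $t^{1+4\vartheta}\le\rho\le t^{1+\omega}$ and $t^N\le\theta\le\rho^{1/4}/4$, and put $n_0=\lceil2N/\delta\rceil$. Consider a pair of tame data such that $E\cap I_x=\emptyset$ and
\[
|z-z'|+t\sup_r|f_r-f_r'|\le\theta\quad\text{on }I_x .
\]
Then there is a process $u^*$ whose law is within $C\theta\sqrt{\ell/\rho}$ of the law of $u'$ in total variation, and for which it is likely that $u^*_{n_0\rho}$ is tame,
\[
|u_{n_0\rho}-u^*_{n_0\rho}|\le t^N\ \text{ on }[x-\tfrac\ell2,x+\tfrac\ell2],\qquad |D_t(x)-D_t^*(x)|\le C\rho^\lambda\theta^{3/4}+Ct^\beta .
\]
\end{lemma}

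\begin{proof}
Let $I^0\supset\dots\supset I^{n_0}$ be concentric arcs that shrink in equal steps from $I_x$ to $[x-\frac\ell2,x+\frac\ell2]$. Let $u^*$ solve the primed equation with forcing $f\ind_{I_x}+f'\ind_{\T\setminus I_x}$ plus a control, and write $w=u-u^*$. For $k<n_0$, the control at time $k\rho+r$, $0\le r<\rho$, is
\[
\rho^{-1}S_r\big(\ind_{I^k}w_{k\rho}\big).
\]
It is switched off if $|w_{k\rho}|>\theta$ somewhere on $I^k$. The total forcing is $\rho$-admissible, and it differs from $f'$ by at most $C\theta\sqrt{\ell/\rho}$ in $L^2$. This gives the total variation bound.

Suppose that $|w_{k\rho}|\le\theta_k$ on $I^k$, where $t^N\le\theta_k\le\theta$. Over the next block the control cancels the term $S_\rho(\ind_{I^k}w_{k\rho})$ exactly. On $I^{k+1}$ we have $d_\rho\le C\theta_k$. So by \eqref{H}, \eqref{eq:gauss} and \eqref{eq:exp} it is likely that, on $I^{k+1}$, the two drift parts differ by at most $C\rho^\lambda\theta_k^{3/4}$ and
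\[
|w_{(k+1)\rho}|\le C\rho^\lambda\theta_k^{3/4}+C\rho^N\le\max(t^{\delta/2}\theta_k,t^N)=:\theta_{k+1}.
\]
Starting from $\theta_0=\theta$ we reach $\theta_{n_0}=t^N$. These blocks contribute at most $C\rho^\lambda\theta^{3/4}$ to $D_t(x)-D_t^*(x)$. On the remaining interval $[n_0\rho,t]$ the distance at $x$ is at most $Ct^N$, so by \eqref{H} it contributes at most $Ct^\beta$.
\end{proof}

\begin{corollary}\label{cor:mean}
Assume $\Hyp(r)$ for all $r\le t$, and consider a pair of tame data.
\begin{enumerate}
\item If $\theta\ge t^N$ and $|z-z'|+t\sup_r|f_r-f_r'|+\ind_E\le\theta$ on $I_x$, then
\[
|K_t(x)-K_t'(x)|\le Ct^{\lambda+\omega/4}\theta^{3/4}+Ct^\beta .
\]
\item If $z=z'$, $f'=0$ and $E=\emptyset$, then $|K_t-K_t'|\le Ct^a\|f\|_\infty\sqrt{t\ell}+Ct^\beta$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take $\rho=t^{1+\omega}$. If $\theta\le\rho^{1/4}/4$, then $E\cap I_x=\emptyset$, and Lemma \ref{lem:steer} bounds the difference by
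\[
Ct^a\min\big(1,\theta\sqrt{\ell/\rho}\,\big)+C\rho^\lambda\theta^{3/4}+Ct^\beta .
\]
For larger $\theta$ the first term alone is an upper bound. By \eqref{eq:exp}, this term is at most $Ct^a(\theta t^{-1/4-\omega})^{3/4}\le Ct^{\lambda+\delta-\omega}\theta^{3/4}$.

(2) Compare $f$ with $f\ind_{I_x}$ by \eqref{H}, and $f\ind_{I_x}$ with $0$ by Girsanov's theorem.
\end{proof}

\section{The Mean of the Drift}

In this section $f=0$. We fix a scale $t$, a point $x$ and a tame $z$, and we put $t_1=t^{1+4\omega}$ and $I=[x-2\ell,x+2\ell]$. The symbol $\lesssim$ means inequality up to a factor $t^{-O(\omega)}$.

\subsection{Local Reference Measures}
We first tilt $\gamma$ so that it concentrates near $z$ around $x$. Let $\chi$ be a smooth bump at scale $\ell$, supported in $I$ and equal to one on $I_x$. Set
\[
\bar z=z(x)+\chi\cdot(S_{t_1}z-z(x)),\qquad z^\sharp=\bar z-t_1\bar z'',\qquad F_0(v)=c_0\exp\Big(-\frac{\|v-z^\sharp\|^2_{L^2(I)}}{2t_1}\Big),
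\]
where $c_0$ makes $F_0\gamma$ a probability measure. This measure is Gaussian with mean $\bar z$ and covariance $(-\partial_x^2+t_1^{-1}\ind_I)^{-1}$. Its variance at a point of $I$ is at most $C\sqrt{t_1}$, and the variance of an increment over distance $d$ is at most $d$. Moreover,
\[
[\bar z]_\sigma\le C[z]_\sigma,\qquad |\bar z-z|\le C[z]_\sigma t_1^{\sigma/2}\ \text{ on }I_x,\qquad \|z^\sharp-z(x)\|_\infty\le C[z]_\sigma\ell^\sigma .
\]
So a sample $v$ of $F_0\gamma$ is likely to be tame and to satisfy
\begin{equation}\label{eq:near}
|v-z|\le t^{1/4+\omega-O(\eta)}\quad\text{on }I_x .
\end{equation}
A Cameron--Martin shift by $\bar z$, for which $\|\bar z'\|_{L^2}^2\lesssim1$, shows that $\log c_0\lesssim1$.

The linear equation is reversible w.r.t.\ $\gamma$. Started from $F_0\gamma$, it therefore has the law $F_\rho\gamma$ at time $\rho\le t$, where $F_\rho(v)=\E F_0(S_\rho v+Z_\rho)$. Gaussian integration gives
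\begin{equation}\label{eq:Frho}
F_\rho(v)=c_\rho\exp\Big(-\tfrac12\big(S_\rho v-z^\sharp,B_\rho(S_\rho v-z^\sharp)\big)_{L^2(I)}\Big),\qquad c_\rho\le c_0,\qquad \frac1{2t}\le B_\rho\le\frac1{t_1}.
\end{equation}
Here $B_\rho$ is the inverse of the sum of $t_1$ and the covariance operator of $Z_\rho|_I$. We call $v$ \emph{typical} if it is tame and $|S_\rho v-z^\sharp|\le t^{1/4-O(\eta)}$ on $I$. Samples of $F_\rho\gamma$ are likely to be typical.

For a cutoff $J\subset I$, let $\nu^V_\rho$ be the probability measure proportional to $F_\rho\,\mu^V_J$. Thus $\nu_\rho^0=F_\rho\gamma$. Two laws are \emph{$\varsigma$-close} if they have a coupling $(v,v')$ with $\Prob(\|v-v'\|_\infty>\varsigma t^{1/4})\le\varsigma$.

\begin{lemma}[Static Coupling]\label{lem:static}
\leavevmode
\begin{enumerate}
\item For $V\in\V$, samples of $\nu_\rho^V$ are likely to be typical, and $\nu^V_\rho$ and $\nu^0_\rho$ are $t^{\kappa/4-O(\vartheta)}$-close.
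\item Let $V_n\in\V$ satisfy \eqref{eq:conv}, and let $\varsigma,t_*>0$. Then $\nu_\rho^{V_n}$ and $\nu_\rho^{V_k}$ are $\varsigma$-close for all large $n,k$, uniformly in $t\in[t_*,s_0]$, $x$, $z$, $J$ and $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=[x_1,x_2]$. On $J$, let $B$ be a Brownian motion and let $X$ solve $dX=h'(X)\,dx+dB$, with $X_{x_1}=B_{x_1}=y$. Extend both paths to $\T$ by linear interpolation plus a common independent Brownian bridge. By the formulas of It\^o and Girsanov, $\mu_J^V$ is the image under $X$ of $\mathsf w\cdot(dy\otimes\Prob)$, where
\[
\mathsf w=\exp\Big(h(X_{x_1})-h(X_{x_2})-\int_JU(X)\Big)\,g_{1-|J|}(X_{x_2}-X_{x_1})\le C
\]
and $g$ is the Gaussian kernel. In the same way $\gamma$ is the image under $B$ of $\mathsf w_0\cdot(dy\otimes\Prob)$, with $\mathsf w_0=g_{1-|J|}(B_{x_2}-B_{x_1})$.

(1) The scale function $\mathsf s(\xi)=y+\int_y^\xi e^{-2(h-h(y))}$ is bi-Lipschitz, and on $J$
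\[
\mathsf s(X)=y+\int e^{-2(h(X)-h(y))}\,dB .
\]
Hence $[X]_\sigma$ and $[B]_\sigma$ have Gaussian tails, uniformly in $V$ and $y$. Put $R=t^{-\vartheta}$. On the event $[X]_\sigma+[B]_\sigma\le R$ we have $|h(X)-h(y)|\le C(R\ell^\sigma)^\kappa=:\varsigma_0$ on $J$. Consequently, outside an event of probability $Ce^{-cR^2}$,
\[
\|X-B\|_\infty\le C\varsigma_0R\ell^\sigma,\qquad [X-B]_\sigma\le C\varsigma_0R,\qquad \mathsf w/\mathsf w_0=1+O(\varsigma_0).
\]
If also $|y-z(x)|\le R^2\ell^\sigma$, then \eqref{eq:Frho} gives $F_\rho(X)/F_\rho(B)=1+O(t^{\kappa/4-O(\vartheta)})$.

It remains to bound the mass outside these events. Let $d=|y-z(x)|$. If $d>R^2\ell^\sigma$, then either one of the two H\"older norms exceeds $cd/\ell^\sigma$, or \eqref{eq:Frho} bounds $F_\rho(X)$ and $F_\rho(B)$ by $c_0e^{-cd^2/\sqrt t}$. So the remaining mass of both $F_\rho(X)\mathsf w$ and $F_\rho(B)\mathsf w_0$ is at most $Cc_0e^{-cR^2}$. This is smaller than any power of $t$, because $\log c_0\lesssim1$. The two densities thus agree up to a factor $1+O(t^{\kappa/4-O(\vartheta)})$ outside a negligible set, and both claims follow.

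(2) Realize all the diffusions from one Brownian motion $\mathsf B$, as $X^n=\mathsf s_n^{-1}(\mathsf B_{\tau_n})$. Here $\mathsf s_n(\xi)=\int_y^\xi e^{-2h_n}$, and $\tau_n$ is the inverse of $\int\exp(4h_n(\mathsf s_n^{-1}(\mathsf B)))$. The occupation density of $X^n$ at $\xi$ is $e^{2h_n(\xi)}$ times the local time of $\mathsf B$ at $\mathsf s_n(\xi)$. By \eqref{eq:conv}, the paths and their occupation densities are Cauchy in probability for the uniform norm, uniformly in $y$ and $J$. The occupation densities are equicontinuous in probability, so the weights are Cauchy as well. The tail bounds of (1) finish the proof.
\end{proof}

\subsection{Comparison of Means by Reversibility}
The next proposition is the central step. It is used twice: to compare a potential with zero, and to compare two regularizations.

\begin{proposition}\label{prop:mean}
Let $V,\tilde V\in\V$ satisfy $\Hyp(r)$ for all $r\le t$. Let $e$ be a function such that $e(r)\ge r^N$ and $e(r)/r^{3/8}$ is nondecreasing. Assume the following.
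\begin{enumerate}
\item For all $r\le t$, the two solutions with common cutoff, common initial condition in $\G_r$ and common noise satisfy $\Prob(\|D_r-\tilde D_r\|_\infty>e(r))\le2r^Q$.
\item The measures $\nu_\rho^V$ and $\nu_\rho^{\tilde V}$ are $t^{\delta/2-1/4}e(t)$-close, for all $x$, $z$, $J$ and $\rho$ as above.
\end{enumerate}
Then $\|K_t-\tilde K_t\|_\infty\le t^{\omega/4}e(t)$ for every common cutoff and every common tame initial condition.
\end{proposition}

\begin{proof}
Write $\Delta_T(v)=K_T-\tilde K_T$ for the initial condition $v$. Call a quantity \emph{negligible} if it is $O(t^{\delta/3}e(t))$. By \eqref{eq:exp}, this includes $t^\beta$ and $t^\lambda e(t)^{3/4}$. Put $m=\lceil t^{-\vartheta}\rceil$ and $r=t/m$. Even $m$ negligible terms have a sum $o(t^{\omega/4}e(t))$.

We estimate $\Delta_t(z)(x)$. By \eqref{H}, replacing $J$ by $J\cap I$ causes a negligible error, so we assume $J\subset I$. By (1), it is likely that $\|u_T-\tilde u_T\|_\infty\le e(t)$ at any given time $T\le t$. By \eqref{H} for $\tilde V$, restarting $\tilde u$ from $u_T$ causes a negligible error. Hence, up to negligible terms,
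\begin{equation}\label{eq:split}
\Delta_{T+T'}(v)=S_{T'}\Delta_T(v)+\E\,\Delta_{T'}(u_T)\qquad\text{for }T+T'\le t .
\end{equation}

\emph{Step 1: Continuity of $\Delta$.} Let $T\in\{t,r\}$. Let $v,v'$ be tame with $|v-v'|\le\theta$ on $I_y$, and let $\rho,\theta$ be as in Lemma \ref{lem:steer} at scale $T$. We claim that, up to negligible terms,
\begin{equation}\label{eq:cont}
|\Delta_T(v)(y)-\Delta_T(v')(y)|\le Ce(T)\Big((\rho/T)^{3/8}+\theta\sqrt{\ell/\rho}\Big).
\end{equation}
Indeed, split at time $n_0\rho$ by \eqref{eq:split}. The first piece is at most $Ce(n_0\rho)\le C(\rho/T)^{3/8}e(T)$. In the second piece, replace the solution started from $v'$ by the steered process $u^*$. This costs $Ce(T)\theta\sqrt{\ell/\rho}$. It is likely that $u_{n_0\rho}$ and $u^*_{n_0\rho}$ are within $T^N$ of each other near $y$. So \eqref{H}, applied to $V$ and to $\tilde V$ separately, shows that the remaining difference is negligible.

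\emph{Step 2: Reduction to local equilibrium.} Apply \eqref{eq:cont} with $T=t$, $\rho=t^{1+\omega}$ and $\theta$ from \eqref{eq:near}. This gives
\[
\Delta_t(z)(x)=\int\Delta_t(v)(x)\,\nu_0^0(dv)+O\big(t^{3\omega/8}e(t)\big).
\]
Start $u$ from $\nu_0^0$ and use \eqref{eq:split}. We remove an initial and a final time interval whose lengths are multiples of $r$ in $[t_1,2t_1]$. This costs $Ct^{3\omega/2}e(t)$. We cut the rest into blocks of length $r$. What remains is a sum of at most $m$ terms $\E\,S_\tau\Delta_r(u_\rho)(x)$ with $\rho,\tau\in[t_1,t]$.

By \eqref{B}, it is likely that $u_\rho$ is within $t^a$ of the linear solution, whose law is $\nu_\rho^0$. By Lemma \ref{lem:static}(1), we can thus couple $u_\rho$ with a sample of $\nu_\rho^V$ so that they are within $2t^a$, except with probability $t^{1/8}$. Apply \eqref{eq:cont} with $T=r$, $\theta=2t^a$ and steering time $r^{1+3\vartheta}$. It shows that replacing $u_\rho$ by this sample costs $Ce(r)/m$ plus a negligible term. It now suffices to prove that, up to negligible terms,
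\begin{equation}\label{eq:goal}
\Big|\int S_\tau\Delta_r(v)(x)\,\nu_\rho^V(dv)\Big|\lesssim m^{-3/4}e(r).
\end{equation}
Indeed, the sum over the blocks is then $\lesssim m^{1/4}e(r)\le m^{-1/8}e(t)\le t^{\vartheta/8}e(t)$, and $\vartheta=A\omega$.

\emph{Step 3: Detailed balance.} Let $\phi$ be a bounded odd function that equals the identity on $[-1,1]$. Define
\[
\Gamma(v,v')=\frac{2F_\rho(v')}{F_\rho(v)+F_\rho(v')}\;\phi\big(S_\tau(v'-v)(x)\big).
\]
The function $F_\rho(v)\Gamma(v,v')$ is antisymmetric and integrable. So reversibility gives
\begin{equation}\label{eq:balance}
\int\E_v\Gamma(v,u_r)\,\nu_\rho^V(dv)=0=\int\E_v\Gamma(v,\tilde u_r)\,\nu_\rho^{\tilde V}(dv).
\end{equation}
The first factor of $\Gamma$ equals $1+\tanh(\frac12\log(F_\rho(v')/F_\rho(v)))$. Since $\rho,\tau\ge t_1$, we can write $\Gamma(v,v')=\Upsilon_v(\xi)$ with $\xi=S_{t_1}(v'-v)$. Let $v$ be typical and $\|\xi\|_\infty\le t^{1/4}$. By \eqref{eq:Frho}, the derivatives w.r.t.\ the supremum norm satisfy
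\begin{equation}\label{eq:ups}
\|\Upsilon_v^{(j)}(\xi)\|\lesssim t^{(1-j)/4}\quad(0\le j\le3),\qquad \Upsilon_v'(0)\zeta=S_{\tau-t_1}\zeta(x).
\end{equation}
In the same region, $\Gamma$ is Lipschitz in both arguments with a constant $\lesssim1$.

Let $\Phi(v)=\E_v\Gamma(v,\tilde u_r)$. For typical $v$ we have $|\Phi(v)|\lesssim t^{1/4}$. By \eqref{H}, the difference $\Phi(v)-\Phi(v')$ is negligible if $v,v'$ are typical and $\|v-v'\|_\infty\le t^{\delta/2}e(t)$. By assumption (2), the integrals of $\Phi$ against $\nu_\rho^V$ and $\nu_\rho^{\tilde V}$ therefore differ by a negligible amount. With \eqref{eq:balance} we conclude that
\begin{equation}\label{eq:negl}
\int\E_v\big[\Gamma(v,u_r)-\Gamma(v,\tilde u_r)\big]\,\nu_\rho^V(dv)\quad\text{is negligible.}
\end{equation}

\emph{Step 4: Expansion.} Fix a typical $v$, and put $\xi=S_{t_1}(\tilde u_r-v)$ and $\zeta=S_{t_1}(u_r-\tilde u_r)$. Heat kernel bounds and \eqref{B} show that it is likely that
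\[
\|S_{t_1}Z_r\|_\infty\lesssim t^{1/4}m^{-1/2},\qquad \|\xi-S_{t_1}Z_r\|_\infty\lesssim t^{1/4}m^{-1},\qquad \|\zeta\|_\infty\le\min(e(r),2r^a).
\]
By Lemma \ref{lem:conc} with one block of length $r$, it is also likely that
\[
\|\zeta-S_{t_1}\Delta_r(v)\|_\infty\lesssim m^{-1/4}e(r)+t^\beta .
\]
Taylor's formula and \eqref{eq:ups} now give
\[
\Upsilon_v(\xi+\zeta)-\Upsilon_v(\xi)=\Upsilon_v'(0)\zeta+\Upsilon_v''(0)\big[S_{t_1}Z_r,\,S_{t_1}\Delta_r(v)\big]+\mathcal R,\qquad |\mathcal R|\lesssim m^{-3/4}e(r)+t^\beta .
\]
The first term on the right has mean $S_\tau\Delta_r(v)(x)$, up to a negligible error. The second has mean zero, since $\Delta_r(v)$ is deterministic. Thus \eqref{eq:negl} implies \eqref{eq:goal}.
\end{proof}

\section{Induction on Scales}

Throughout this section $M=\lceil s^{-\eta}\rceil$ and $t=s/M$. We write $D^{(i)}$ for the drift part over $[it,(i+1)t]$, so that
\begin{equation}\label{eq:blocks}
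D_{jt}=\sum_{i<j}S_{(j-1-i)t}D^{(i)} .
\end{equation}
For small $s$ we have $Mt^{\omega/4}\le1$ and $\ell\le\sqrt s$. Likely events at scale $t$ fail with probability $o(s^Q)$, because $(1+\eta)(Q-1)>Q$. We apply Lemma \ref{lem:conc} to sums like \eqref{eq:blocks}, and bound the last term, which is not smoothed, by $L$. This gives the fluctuation bound
\begin{equation}\label{eq:fluct}
CM^{1/4}\log^3(1/t)\,L+CMt^\beta,\qquad\text{where } Mt^\beta=M^{1-\beta}s^\beta=o(s^\beta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:short}]
Fix $V\in\V$. Since $V'$ is bounded, $\|D_s\|_\infty\le C_Vs$ and $[D_s]_\sigma\le C_Vs^{3/4}$. Gronwall's lemma in the supremum norm weighted by $d_s$, together with \eqref{eq:gauss}, gives $|D_s-D_s'|\le C_Vs\min(d_s,1)$. So $\Hyp(s)$ holds below some scale depending on $V$. Since $t\le s^{1+\eta}$, it suffices to prove $\Hyp(s)$ for $s\le s_0$ under the assumption that $\Hyp(r)$ holds for all $r\le t$.

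By \eqref{eq:holder} and induction on $i$, it is likely that every block obeys the bounds in \eqref{B} and that $[u_{it}]_\sigma\le2s^{-\eta}$ for all $i$. The restarted data are then tame at scale $t$.

\emph{Proof of \eqref{B}.} Apply Proposition \ref{prop:mean} with $\tilde V=0$ and $e(r)=r^a$. Its first assumption is \eqref{B}. Its second follows from Lemma \ref{lem:static}(1), since $\delta/2-1/4+a=\kappa/4-\delta/2$. Together with Corollary \ref{cor:mean}(2) and $\|f\|_\infty\le s^{-3/4}$, this bounds the mean of each block by
\[
t^{a+\omega/4}+Ct^aM^{-3/4}\log(1/t)+Ct^\beta .
\]
Add these bounds and \eqref{eq:fluct} with $L=t^a$. It is likely that
\[
\|D_s\|_\infty\le CM^{1/4}\log^3(1/t)\,t^a+CMt^\beta\le s^a ,
\]
because $a>1/4$. Moreover $[S_tg]_\sigma\le Ct^{-1/4}\|g\|_\infty$, so $[D_s]_\sigma\le t^\delta+CMt^{a-1/4}\le s^\delta$.

\emph{Proof of \eqref{H}.} Let $w=u-u'$ and $Y_i=D^{(i)}-D'^{(i)}$. By \eqref{eq:gauss}, the part of $w_{jt}$ that does not come from the drift is bounded by $C_0d_s$. We claim that it is likely that $|w_{jt}|\le2C_0d_s$ for all $j$. Suppose this holds at the times $it$ with $i<j$. Then the restarted pairs have distance at most $Cd_s$ at scale $t$, and \eqref{H} gives
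\[
|Y_i|\le L:=Ct^\lambda d_s^{3/4}.
\]
Since $d_s\ge s^N$, \eqref{eq:exp} shows that $\sum_{i<j}|S_{(j-1-i)t}Y_i|\le CMs^{3\delta/4}d_s\le C_0d_s$. This proves the claim.

As $d_s$ is $s$-slow and $\ell\le\sqrt s$, Corollary \ref{cor:mean}(1) applies at every $x$ with $\theta=Cd_s(x)$. It bounds the mean of $Y_i$ by $Ct^{\omega/4}L+Ct^\beta$. Add these bounds and \eqref{eq:fluct}. It is likely that
\[
|D_s-D_s'|\le CM^{1/4-\lambda}\log^3(1/t)\,s^\lambda d_s^{3/4}+o(s^\beta)\le s^\lambda d_s^{3/4},
\]
because $\lambda>1/4$ and $s^\beta\le s^\lambda d_s^{3/4}$.
\end{proof}

\begin{proposition}[Consistency]\label{prop:cons}
Let $V_n\in\V$ satisfy \eqref{eq:conv}, and let $\tau\le s_0$. For all large $n,k$, the unforced solutions with common cutoff, common initial condition in $\G_\tau$ and common noise satisfy
\[
\Prob\big(\|u^n_\tau-u^k_\tau\|_\infty>2\tau^N\big)\le2\tau^Q .
\]
\end{proposition}

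\begin{proof}
Let $e(s)=\tau^Ns^{3/8}+s^N$. We show that, for all $s\le\tau$ and all initial conditions in $\G_s$,
\begin{equation}\label{eq:C}
\Prob\big(\|D_s^n-D_s^k\|_\infty>e(s)\big)\le2s^Q .
\end{equation}
Since $a>3/8$, this follows from \eqref{B} for $s\le s_*$, where $s_*>0$ does not depend on $n,k$. By Lemma \ref{lem:static}(2), for large $n,k$ the second assumption of Proposition \ref{prop:mean} holds for all $t\in[s_*^2,\tau]$.

Let $s>s_*$, and assume \eqref{eq:C} at all scales up to $t$. Let $w=u^n-u^k$. Split the difference of the drift parts of the $i$-th block as $Y_i+R_i$. The term $Y_i$ compares the initial conditions $u^n_{it}$ and $u^k_{it}$ under the potential $V_n$. The term $R_i$ compares the potentials $V_n$ and $V_k$ from the initial condition $u^k_{it}$.

By Proposition \ref{prop:mean}, the mean of $R_i$ is at most $t^{\omega/4}e(t)$. By \eqref{eq:fluct} with $L=e(t)\le M^{-3/8}e(s)$, it is likely that for all $j\le M$
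\[
\Big\|\sum_{i<j}S_{(j-1-i)t}R_i\Big\|_\infty\le CM^{-1/8}\log^3(1/t)\,e(s)+o(s^\beta)\le\tfrac12e(s).
\]
If $\|w_{it}\|_\infty\le e(s)$ for all $i<j$, then \eqref{H} and \eqref{eq:exp} give
\[
\sum_{i<j}\|Y_i\|_\infty\le Mt^\lambda(2e(s))^{3/4}\le\tfrac12e(s).
\]
By induction on $j$, it is likely that $\|w_s\|_\infty\le e(s)$. This proves \eqref{eq:C}, and $e(\tau)\le2\tau^N$.
\end{proof}

\section{Construction of the Solution}

From now on $J=\T$. We write $P_t^V$ for the transition kernels of the unforced equation and $\mu^V=\mu^V_\T$.

\begin{lemma}[Uniform Strong Feller Property]\label{lem:feller}
Let $V\in\V$, $\rho\le s_0$ and $T\ge2\rho$. If $z,z'\in\G_\rho$ and $\|z-z'\|_\infty\le\rho^{3/4}$, then
\[
\|P_T^V(z,\cdot)-P_T^V(z',\cdot)\|_{\TV}\le C\rho^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $\varpi(\rho)$ be the supremum of the left-hand side over such $z,z',T$. Let $u^*$ start from $z'$ with forcing $\rho^{-1}S_r(z-z')$ at time $r\le\rho$. This forcing is $\rho$-admissible and changes the law by at most $\rho^{1/4}$. The pair has distance $d_\rho\le3\rho^{3/4}$, and $u_\rho-u_\rho^*=D_\rho-D_\rho^*$. Put $\rho'=\rho^{13/12}$. By \eqref{H}, \eqref{B} and \eqref{eq:holder}, outside an event of probability $C\rho^Q$ we have $u_\rho,u_\rho^*\in\G_{\rho'}$ and
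\[
\|u_\rho-u^*_\rho\|_\infty\le\rho^\lambda(3\rho^{3/4})^{3/4}\le(\rho')^{3/4}.
\]
Hence $\varpi(\rho)\le C\rho^{1/4}+\varpi(\rho')$. For the fixed Lipschitz drift, the Bismut--Elworthy--Li formula shows that $\varpi(\rho)\to0$ as $\rho\to0$. Iterating gives the claim.
\end{proof}

\begin{lemma}[A Priori Bounds]\label{lem:tight}
Fix $z\in C^\sigma(\T)$ and $T>0$. As $V$ ranges over $\V$, the laws of the unforced solutions are tight in $C([0,T]\times\T)$, and the variables $\sup_{t\le T}[u_t]_\sigma$ are bounded in probability.
\end{lemma}

\begin{proof}
First let $s\le s_0$ and $[u_0]_\sigma\le\frac12s^{-\eta}$. For a dyadic subinterval of $[0,s]$ of length $r$, consider the event that $u$ lies in $\G_r$ at its left endpoint but its drift part violates a bound in \eqref{B}. The union of these events has probability at most $Cs^Q$. Outside this union and the event in \eqref{eq:gauss}, induction on the number of binary digits of $t/s$ shows that $u_t\in\G_s$ at all dyadic times, hence at all times. So every dyadic block obeys \eqref{B}. This gives a uniform modulus of continuity on $[0,s]\times\T$, and, with probability $1-Cs^Q$, also $\|u_s-u_0\|_\infty\le1$. Call such an interval \emph{good}.

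Now fix a small $\rho$. The interval $[0,2\rho]$ is good with probability $1-C\rho^Q$. Choose a smooth $z'$ with $[z']_\sigma\le[z]_\sigma$ and $\|z-z'\|_\infty\le\frac12\rho^{3/4}$. Let $\pi$ be $\mu^V$ conditioned on $\|v-z'\|_\infty+[v-z']_\sigma\le\frac12\rho^{3/4}$. By Lemma \ref{lem:gibbs}(2), $\pi\le C_{\rho,z}\,\mu^V$ uniformly in $V$. By Lemma \ref{lem:feller}, the law of the path after time $2\rho$ is within $C\rho^{1/4}$ of the corresponding law for the solution started from $\pi$.

For that solution, take $s$ small. Consider the first $j\le T/s$ for which $[u_{js}]_\sigma>\frac12s^{-\eta}$ or $[js,(j+1)s]$ is not good. At that time $\|u_{js}\|_\infty\le C_{T,z}/s$. By invariance of $\mu^V$ and Lemma \ref{lem:gibbs}(1), such a $j$ exists with probability at most
\[
C_{\rho,z,T}\,\big(s^{-2}e^{-cs^{-2\eta}}+s^{Q-1}\big).
\]
Let $s\to0$ and then $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
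Choose $\Lambda$ so that all $V_n$ lie in $\V$.

(1) Fix $T>0$, and let $\tau\le s_0$ divide $T$. Let $u^\pm$ solve the equation with potential $V_n$, initial condition $z$ and constant forcing $\pm4\tau^{N-1}$. By monotonicity, $u^-\le u^n\le u^+$. We show that $u^k$ lies between $u^-$ and $u^+$ as well.

Let $\Phi_j$ and $\Phi_j^\pm$ be the solution maps for $V_n$ over $[j\tau,(j+1)\tau]$, without and with forcing. Suppose that $u^k_{j\tau}\in\G_\tau$. By \eqref{H} and Proposition \ref{prop:cons}, for large $n,k$ and with conditional probability at least $1-4\tau^Q$,
\[
\Phi_j^+(u^k_{j\tau})\ \ge\ \Phi_j(u^k_{j\tau})+4\tau^N-\tau^\lambda(5\tau^N)^{3/4}\ \ge\ \Phi_j(u^k_{j\tau})+2\tau^N\ \ge\ u^k_{(j+1)\tau},
\]
and similarly $\Phi_j^-(u^k_{j\tau})\le u^k_{(j+1)\tau}$. The maps $\Phi_j^\pm$ are increasing. By induction on $j$ we get $u_T^-\le u^k_T\le u_T^+$ outside an event of probability at most
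\[
\eps(\tau)=4T\tau^{Q-1}+\sup_k\Prob\Big(\sup_{t\le T}[u_t^k]_\sigma>\tau^{-\eta}\Big).
\]
By Lemma \ref{lem:tight}, $\eps(\tau)\to0$ as $\tau\to0$. By Girsanov's theorem, the laws of $u^+$ and $u^-$ are within $8\sqrt T\tau^\delta$ in total variation. Therefore, for large $n,k$,
\begin{align*}
\E\int_\T|\arctan u^n_T-\arctan u^k_T|\,dx&\le\E\int_\T(\arctan u_T^+-\arctan u_T^-)\,dx+C\eps(\tau)\\
&\le C\sqrt T\tau^\delta+C\eps(\tau).
\end{align*}
So $u^n_T$ is Cauchy in measure on $\Omega\times\T$ for every $T$. By tightness, $u^n$ is Cauchy in probability in $C([0,T]\times\T)$. The limit is adapted to $W$ because each $u^n$ is. Interlacing two approximating sequences shows that it depends only on $(h,U)$, $z$ and $W$.

(2) By Lemma \ref{lem:tight}, $u$ takes values in $C^\sigma(\T)$. Lemma \ref{lem:feller} with $\rho=\|z-z'\|_\infty^{4/3}$ gives the stated total variation bound for every $V_n$, and this bound is preserved under weak limits. It follows that, for bounded continuous $F$ and $t>0$, $P_t^{V_n}F\to P_tF$ uniformly on bounded subsets of $C^\sigma(\T)$. Together with Lemma \ref{lem:tight}, this allows us to pass to the limit in the Markov property. Together with Lemma \ref{lem:gibbs}(1) and (3), it allows us to pass to the limit in
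\[
\int G\,P_t^{V_n}F\,d\mu^{V_n}=\int F\,P_t^{V_n}G\,d\mu^{V_n}
\]
for bounded continuous $F,G$ that vanish when $|v(0)|$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We have $V_n=\frac12h_n''-\frac12h_n$. The functions $h_n$ are bounded in $C^\kappa$ for some $\kappa>3/4$ and converge uniformly. The renormalized drift belongs to the potential $V_n+\frac12(h_n')^2$, which has the form \eqref{eq:V} with $U_n=-\frac12h_n$. So Theorem \ref{thm:main} applies.

If $\alpha>-2$ or $V$ is a finite measure, then $h_n'$ is bounded and converges in $L^1(y,y+1)$, uniformly in $y$. In this case $V_n$ itself has the form \eqref{eq:V} with $U_n=-\frac12h_n-\frac12(h_n')^2$, and \eqref{eq:conv} holds.
\end{proof}

\begin{remark}[The Counterterm Is Needed]\label{rem:needed}
Let $\chi\in C_c^\infty(\R)$ be nonzero, $h_n(y)=n^{-1}\chi(y)\cos(ny)$ and $V_n=\frac12h_n''$. Then $b_n\to0$ in $C^\alpha$ for every $\alpha<-2$. However, $V_n$ has the form \eqref{eq:V} with $U_n=-\frac12(h_n')^2$, and \eqref{eq:conv} holds with $h=0$ and $U=-\chi^2/4$. By Theorem \ref{thm:main}, the solutions converge to the solution with the nonzero drift $\frac14\chi\chi'$.
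\end{remark}

\begin{remark}[Discussion and Open Problems]
The condition $\kappa>3/4$ is what allows $N>1$, so that the errors $\tau^N$ are summable over $1/\tau$ steps. Heuristically, the drift acts on the difference of two solutions like a multiplicative noise with a $\kappa$-H\"older coefficient. For such noises, $3/4$ is the threshold for pathwise uniqueness \cite{MP11,MMP14}. We therefore expect that $-9/4$ cannot be improved in the H\"older scale, but we do not prove this. We also do not characterize the limit by an equation that avoids regularization. The reflected Brownian bridge corresponds to $e^h=\ind_{[0,\infty)}$, which is critical and is not covered by our method.
\end{remark}

\appendix
\section{Some Technical Results}

Let $p_t^h$ be the transition density of the diffusion with generator $\frac12e^{-2h}\partial(e^{2h}\partial)$. In the coordinate $\int e^{2h}$, this is a uniformly elliptic operator in divergence form. Hence $p^h_t$ satisfies two-sided Gaussian bounds and is H\"older continuous, with constants that depend only on $\|h\|_\infty$, see \cite{Aro67,Str88}.

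\begin{lemma}[Gibbs Measures]\label{lem:gibbs}
The following holds uniformly in $V\in\V$.
\begin{enumerate}
\item For $L,R\ge1$, $\mu^V\{|v(0)|\le L,\ [v]_\sigma>R\}\le CLe^{-cR^2}$.
\item For Lipschitz $z$ and $\eps>0$, $\mu^V\{\|v-z\|_\infty+[v-z]_\sigma\le\eps\}\ge c_{z,\eps}>0$.
\item Under \eqref{eq:conv}, $\int F\,d\mu^{V_n}\to\int F\,d\mu$ for every bounded continuous $F$ that vanishes when $|v(0)|$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
By the formulas of It\^o and Girsanov, $\mu^V$ is $\exp(-\int U(v_x)\,dx)$ times the loop measure whose finite-dimensional densities are cyclic products of the kernels $p^h$. The first factor lies between $e^{-\Lambda}$ and $e^\Lambda$.

(1) By the Gaussian upper bound, the increments are sub-Gaussian at the Brownian scale. Dyadic chaining gives the claim.

(2) By the Gaussian lower bound, the event that $|v-z|\le k^{-1/2}$ at all points $j/k$ has measure at least $c_{z,k}>0$. Given these values, the pieces of $v$ are independent bridges whose endpoints are $O(k^{-1/2})$ apart. By the two-sided bounds, each piece has seminorm at most $C_zk^{\sigma-1/2}$ with probability at least $1/2$. If this holds for all pieces, then $\|v-z\|_\infty+[v-z]_\sigma\le C_zk^{\sigma-1/2}$. Take $k$ large.

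(3) As in the proof of Lemma \ref{lem:static}(2), the diffusions converge jointly with $\int U_n(X^n)$. By equicontinuity, $p^{h_n}\to p^h$ locally uniformly. On the arc $[0,1-\eps]$, the measure $\mu^{V_n}$ is the law of the diffusion with Lebesgue starting point, weighted by
\[
\exp\Big(-\int_0^{1-\eps}U_n(X^n)\Big)\,p_\eps^{h_n}(X^n_{1-\eps},X^n_0)\,(1+O(\eps)).
\]
Let $n\to\infty$ and then $\eps\to0$, using the tightness given by (1).
\end{proof}

\end{document}
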